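\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Lie}{{\sf L}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\begin{document}

\title{Steady Ricci Solitons from Ancient Ricci Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete steady gradient Ricci solitons on all trivial vector bundles of rank at least two, and on all complex line bundles, over any compact shrinking Ricci soliton. Every compact noncollapsed Type I ancient Ricci flow is a limit of such solitons.
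\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{\bf Introduction}

This article concerns the existence of steady Ricci solitons on vector bundles over a compact base. A steady soliton is a complete Riemannian metric $g$, together with a complete vector field $X$, such that
\begin{equation}\label{RS}
2\,\ric(g)=\Lie_X g .
\end{equation}
Here $\Lie$ is the Lie derivative. The soliton is of gradient type if $X$ is a gradient.

The basic examples are Hamilton's cigar on $\R^2$ and the Bryant solitons on $\R^{k+1}$, $k\ge2$ \cite{Bry}. Ivey \cite{Iv} added one Einstein factor. Dancer and Wang \cite{DW} found solitons on $\R^{k+1}\times N$, for $k\geq 2$ and $N$ any product of compact positive Einstein manifolds, and the case $k=1$ was treated in \cite{BDW}. There are also non-K\"ahler examples on nontrivial bundles \cite{St}, \cite{Ap}, \cite{Wi}, \cite{Chi}. For line bundles these require the base to be a Fano K\"ahler--Einstein manifold, or a product of such, with Chern class adapted to the K\"ahler classes. All these constructions reduce (\ref{RS}) to ordinary differential equations. Other methods have given K\"ahler solitons \cite{CD} and positively curved flying wings \cite{Lai}, \cite{CLL}.

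In this paper we remove the Einstein hypothesis and, for line bundles, all conditions on the Chern class. Let $N$ be a compact manifold with a noncollapsed Type I ancient Ricci flow, for instance the flow of a shrinking soliton. We show that $\R^{k+1}\times N$, for every $k\ge1$, and the total space of every complex line bundle over $N$, carry infinitely many complete steady gradient solitons. The given flow is recovered from them as a limit (see Theorem \ref{main}). For $k\ge2$ the solitons are noncollapsed and asymptotic to $\R\times S^k\times N$, where $N$ carries the shrinker from which the flow emerges. No other metrics on $N$ can occur in such a limit (Proposition \ref{converse}).

The base need not have any symmetry. It may be a Koiso--Cao soliton \cite{Ko}, \cite{Ca}, any toric Fano manifold \cite{WZ}, or the non-K\"ahler shrinker of \cite{BW}. Flows which are not self-similar emerge from every shrinker that is not a local maximum of Perelman's entropy $\nu$ \cite{Kr}; see also \cite{Li}. To our knowledge the result for arbitrary line bundles is new even when $N$ is Einstein.

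The idea is to use the potential of the Bryant soliton or the cigar as backward time for the flow on $N$. The resulting approximate soliton is a relative of the space-time metrics of Perelman \cite[\S6]{Pe} and Cabezas-Rivas and Topping \cite{CT}, and the limit is analogous to Ilmanen's elliptic regularisation of mean curvature flow \cite{Il}. We improve the approximation near infinity by solving heat equations on $N$, and then correct it using a maximum principle. For Bryant fibres the barrier rests on an inequality of Anderson--Chow type \cite{AC}, as in \cite{Bre} and \cite{Car}. Cigar fibres give an obstruction, which we remove by solving an eigenvalue problem on $N$.

\section{\bf Ancient flows}

Let $N^n$ be closed and connected. We write an ancient Ricci flow on $N$ in backward time, as a family $\bar h(\tau)$, $\tau\ge0$, with $\partial_\tau\bar h=2\,\ric(\bar h)$. Let $h_\infty$ be a shrinker, so that $\ric(h_\infty)+\nabla^2\phi=\frac12h_\infty$ for some function $\phi$. We say that $\bar h$ \emph{emerges from} $h_\infty$ if there are diffeomorphisms $\Theta_\tau$ with
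\begin{equation}\label{emerge}
(1+\tau)^{-1}\Theta_\tau^*\bar h(\tau)\longrightarrow h_\infty
\quad\text{smoothly as }\tau\to\infty .
\end{equation}
We assume this throughout. It holds for the self-similar flow of any compact shrinker.

\begin{rmk}\label{typeI}
Condition (\ref{emerge}) holds for every ancient flow on $N$ which is of Type I ($\tau|\Rm|$ is bounded) and noncollapsed on all scales. Indeed, the diameter is then at most $C\sqrt{1+\tau}$ by the distance distortion estimate \cite[\S17]{Ha}. So $\tau_i^{-1}\bar h(\tau_i)$ converges modulo diffeomorphisms to a metric on $N$, for some $\tau_i\to\infty$. Chan, Ma and Zhang \cite[Theorem 1.8, Corollary 1.3]{CMZ} prove that such a limit is a shrinker and that the whole rescaled flow converges to it modulo diffeomorphisms.
\end{rmk}

For a large parameter $a$ put
\[
h(\tau)=a\,\bar h(\tau/a),\qquad w=a+\tau,\qquad z=w/a .
\]
Constants will always be independent of $a$. For a family of tensors $\zeta(\tau)$ on $N$, the notation $\zeta=O(b)$ means that $|\partial_\tau^i\nabla^j\zeta|\le C_{ij}\,b\,w^{-(i+j)/2}$ for all $i,j$. By (\ref{emerge}), $\Rm_h=O(w^{-1})$, $\partial_\tau\Rm_h=O(w^{-2})$, and the injectivity radius is at least $c\sqrt w$.

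Let $\Delta_L$ be the Lichnerowicz Laplacian. It is $\Delta$ on functions, $\Delta-\ric$ on one-forms, and $u\mapsto\Delta u+2\mathring Ru-\ric\circ u-u\circ\ric$ on symmetric two-tensors, where $\mathring Rg=\ric$. On these three kinds of tensor set
\[
\square=\partial_\tau+\Delta_L .
\]

\begin{lemma}\label{heat}
Let $\gamma'<\gamma$ be real numbers and $B>0$. If $q=O(Bw^{-1}z^{-\gamma})$, then $\square\zeta=q$ has a solution on $\tau\geq0$ with
\[
\zeta=O(Bz^{-\gamma'}),\qquad \partial_\tau\zeta=O(Bw^{-1}z^{-\gamma'}).
\]
The solution is given by a linear operator which commutes with rescaling. This operator is continuous under locally smooth convergence of sources obeying uniform bounds.
\end{lemma}

\begin{proof}
It suffices to bound the spatial derivatives of $\zeta$ in terms of those of $q$, since the equation then controls the $\tau$-derivatives. That assertion is scale invariant, so we take $a=B=1$.

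Put $\tau_j=e^j-1$. Let $H$ be the $L^2$ space of tensors of the given rank $l$, for the metric $h_\infty$ and the measure $e^{-\phi}dV$. Represent $\zeta(\tau_j)$ by $\zeta_j=e^{-jl/2}\Theta_{\tau_j}^*\zeta(\tau_j)\in H$. The equation is parabolic for decreasing $\tau$, and solving it from $\tau_{j+1}$ to $\tau_j$ gives
\begin{equation}\label{step}
\zeta_j=\mathcal T_j\zeta_{j+1}+q_j,\qquad \|q_j\|\le Ce^{-\gamma j}.
\end{equation}
For the self-similar flow, pulled back by the soliton diffeomorphisms, the corresponding operator is $e^{\mathcal A}$. Here $\mathcal A=\Delta-\nabla_{\nabla\phi}+2\mathring R$, the last term being present only in rank two. This operator is self-adjoint on $H$, with discrete spectrum bounded above.

Ricci flow depends continuously on its initial metric. Hence our flow on $[\tau_j,\tau_{j+1}]$, rescaled and pulled back by $\Theta_{\tau_{j+1}}$, converges to the self-similar flow. This gives a second diffeomorphism which almost identifies $e^{-j}h(\tau_j)$ with $h_\infty$. By Arzel\`a--Ascoli, it differs from $\Theta_{\tau_j}$ by a map whose $C^\infty$ distance from some isometry $J_j$ of $h_\infty$ tends to zero. As the solution operators are smoothing,
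\begin{equation}\label{Tj}
\|\mathcal T_j-J_j^*e^{\mathcal A}\|\longrightarrow0 .
\end{equation}
Isometries preserve $\phi$, so $J_j^*$ is unitary and commutes with $\mathcal A$.

Choose $\gamma''\in(\gamma',\gamma)$ outside the spectrum of $\mathcal A$, and split $H=H_+\oplus H_-$ according as the eigenvalue is above or below $\gamma''$. Then $e^{-\gamma''}J_j^*e^{\mathcal A}$ is a uniform contraction on $H_-$, and its inverse is a uniform contraction on $H_+$. Consider (\ref{step}) for $j\ge j_0$, with $J_j^*e^{\mathcal A}$ in place of $\mathcal T_j$. We solve it on $H_-$ by summing from $j=\infty$, and on $H_+$ by starting from zero at $j_0$. This gives a solution operator which is bounded for the norm $\sup_je^{\gamma''j}\|\cdot\|$, uniformly in $j_0$. For large $j_0$, (\ref{Tj}) and a Neumann series give such an operator for (\ref{step}) itself.

We continue the solution down to $\tau=0$, and parabolic regularity gives the derivative bounds. Continuity holds because a locally convergent sequence which is bounded for the exponent $\gamma$ converges in norm for the exponent $\gamma''$.
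\end{proof}

\begin{lemma}\label{YM}
Every circle bundle over $N$ has connection forms $\theta(\tau)$, $\tau\ge0$, whose curvatures $\Omega$ satisfy $\partial_\tau\theta=\delta\Omega$ and $\Omega=O(w^{-1})$.
\end{lemma}

\begin{proof}
Again take $a=1$. We solve $\partial_\tau\Omega=d\delta\Omega$ in the required cohomology class, putting $\Omega_j=\Theta_{\tau_j}^*\Omega(\tau_j)$. As in (\ref{Tj}), the map $\Omega_{j+1}\mapsto\Omega_j$ on closed forms is $J_j^*e^{-d\delta_\phi}+o(1)$, where $\delta_\phi=\delta+\iota_{\nabla\phi}$. For large $j$ it acts on cohomology exactly as $J_j^*$ does, since nearby diffeomorphisms are homotopic.

Split $\Omega_j$ into its $\delta_\phi$-coclosed and exact parts. For large $j$ the norm of the first part is independent of $j$. As $d\delta_\phi$ is positive definite on exact forms, the norms $e_j$ of the second part satisfy $e_j\le\vartheta e_{j+1}+C$ with $\vartheta<1$. So the solutions which start at $j=J$ with $e_J=0$ are bounded independently of $J$. Letting $J\to\infty$ gives $\Omega(\tau)$, and parabolic regularity gives its bounds. Choose $\theta(0)$ with curvature $\Omega(0)$ and integrate $\partial_\tau\theta=\delta\Omega$.
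\end{proof}

\section{\bf Approximate solitons}

Let $(F,g_F,f)$ be the Bryant soliton or the cigar, normalised by
\[
\ric_F=\nabla^2f,\qquad R_F+|\nabla f|^2=1,\qquad \min f=0 .
\]
Put $Z=\nabla f$ and $\rho=1+f$. For any vector field $Y$ write $\Delta_Y=\Delta+\nabla_Y$. In both cases $|\nabla^j\Rm_F|\le C_j\rho^{-1-j/2}$. We treat two situations together.

\smallskip
{\bf Case I.} $F$ is the Bryant soliton on $\R^{k+1}$, $k\ge2$, and $M=F\times N$, with its $O(k+1)$ action. Recall from \cite{Bry} and \cite[Ch.~1]{Cetc} that $F$ has positive sectional curvature, that $R_F$ is comparable to $\rho^{-1}$, and that the squared radius of the orbits is asymptotic to $2(k-1)f$. We put $\kappa=1$, and terms involving $\Omega$, $\nu$ or $\xi$ below are to be omitted.

\smallskip
{\bf Case II.} $F=\C$ is the cigar, and $M$ is a Hermitian line bundle over $N$, with its $U(1)$ action. Here
\[
g_F=\frac{4|dx|^2}{1+|x|^2},\qquad f=\log(1+|x|^2),\qquad R_F=e^{-f}.
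\]
We write $\xi$ for the Killing field $JZ$ and for its dual one-form. We take $\theta(\tau)$ from Lemma \ref{YM}, normalised by $\theta(\xi)=1$. We put $\kappa=1+\lambda/a$, where $\lambda$ is a parameter in a bounded interval.

\smallskip
All tensors on $M$ will be invariant. Regard $\tau=f/\kappa$ as a function on $M$, so that $\rho\le Cw$, and set
\begin{equation}\label{ansatz}
G=g_F+h(\tau),\qquad X=(\kappa-R_h/\kappa)\,Z .
\end{equation}
In Case II the horizontal spaces are those of $\theta(\tau)$. Thus $G=dr^2+|Z|^2\theta(\tau)^2+h(\tau)$, where $r$ is the distance from the origin in $F$. The metric $G$ is smooth and complete.

For a tensor on $M$, the notation $u=O(b)$ means that $|\nabla^ju|\le C_j\,b\,\rho^{-j/2}$ for all $j$. Around a point $p$ consider the product of the balls of radius $c\sqrt{\rho(p)}$ in $F$ and in $N$. In Case II trivialise the bundle there by the radial gauge for $\theta(\tau(p))$. Since $\partial_\tau h$ and $\Omega$ are $O(w^{-1})$ and $\partial_\tau\theta=O(w^{-3/2})$, on this set we have
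\begin{equation}\label{frozen}
G=g_F+h(\tau(p))+O(\rho^{1/2}w^{-1}),
\end{equation}
where the first two terms form a Riemannian product. In particular $\Rm_G=\Rm_F+O(w^{-1})$ and $\nabla X=\ric_F+O(w^{-1})$.

We write $\odot$ for the symmetric product, with $\beta\odot\beta=\beta\otimes\beta=\beta^2$. For a two-tensor $P$ we put $(P^2)_{ij}=P_{il}P_{jl}$ and $|P|^2=\tr P^2$.

\begin{lemma}\label{error}
The tensor $E=-2\,\ric(G)+\Lie_XG$ satisfies
\[
E=2(\kappa-1)\ric_F+2|\ric_h|^2df^2-\tfrac12|\Omega|^2\xi^2+\Xi+O(a^{-3/2}z^{-1}\rho^{-1}),
\]
where $\Xi=2\,\partial_\tau\ric_h-4\,\ric_h^2+\Omega^2=O(w^{-2})$.
\end{lemma}

\begin{proof}
Consider first any metric $g_B+{\sf h}(\sigma)$ on a product, where $\sigma$ is a function on the first factor $B$. Put $P=\frac12{\sf h}'$. The Ricci tensor of this metric is
\begin{align*}
&\ric_B-(\tr P)\nabla^2\sigma-\big((\tr P)'+|P|^2\big)d\sigma^2+2\,d\sigma\odot(\dv P-d\tr P)\\
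&\qquad+\ric_{\sf h}-(\Delta\sigma)P-|\nabla\sigma|^2\big(P'-2P^2+(\tr P)P\big),
\end{align*}
where $\nabla\sigma$, $\nabla^2\sigma$, $\Delta\sigma$ refer to $B$, and $\dv P$, $d\tr P$ to ${\sf h}$. Its Lie derivative along $\mu\nabla\sigma$ is $2(\mu\nabla^2\sigma+\mu|\nabla\sigma|^2P+d\mu\odot d\sigma)$.

Suppose that $P$ is a constant multiple of $\ric_{\sf h}$, and that $\mu=c-\tr P$ with $c$ constant. The mixed terms then cancel by the Bianchi identity, and $-2\,\ric+\Lie_{\mu\nabla\sigma}$ applied to the metric equals
\begin{equation}\label{general}
\begin{split}
&2(c\nabla^2\sigma-\ric_B)+2|P|^2d\sigma^2-2\,\ric_{\sf h}\\
&\qquad+2(\Delta\sigma+c|\nabla\sigma|^2)P+2|\nabla\sigma|^2(P'-2P^2).
\end{split}
\end{equation}
Take $B=F$, $\sigma=f$, $c=\kappa$ and $P=\ric_h/\kappa$. Using $\Delta f=R_F=1-|Z|^2$ and $|\kappa-1|\le C/a$, we obtain the lemma when the connection is trivial.

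In general, away from the zero section $G$ is a circle bundle metric over $dr^2+h(\tau)$. The fibre has length proportional to $\varphi=|Z|$, and the curvature is $\mathcal F=\Omega+d\tau\wedge\delta\Omega$. By the Kaluza--Klein formulae the connection adds to the Ricci tensor the terms
\[
\tfrac14|\mathcal F|^2\xi^2-\tfrac12\varphi^2\mathcal F^2+\xi\odot\varphi^{-3}\delta(\varphi^3\mathcal F).
\]
Since $\partial_r\tau=\varphi/\kappa$, $\partial_r\varphi=\frac12R_F$ and $\delta\delta\Omega=0$ on $N$, these equal
\[
\tfrac14|\Omega|^2\xi^2-\tfrac12\Omega^2+\xi\odot\delta\Omega+O(w^{-3/2}\rho^{-1}).
\]
The connection adds $2X(\tau)\,\xi\odot\delta\Omega$ to $\Lie_XG$, and $X(\tau)=1+O(\rho^{-1})$. So the terms in $\delta\Omega$ cancel up to the stated error.
\end{proof}

We now use DeTurck's trick. For $g=G+u$ let $W^l=g^{ij}(\Gamma(g)-\Gamma(G))^l_{ij}$ and
\begin{equation}\label{Phi}
\Phi(u)=-2\,\ric(g)+\Lie_{X+W}\,g=E+Lu+Q(u),\qquad L=\Delta_L+\Lie_X .
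\end{equation}
Here $Q(u)=u*\nabla^2u+\nabla u*\nabla u+\Rm_G*u*u$, with coefficients depending smoothly on $u$ \cite{Sh}. Any zero of $\Phi$ solves (\ref{RS}), with vector field $X+W$. We do not need $W$ to vanish.

On $F$ let $L_F=\Delta_L+\Lie_Z$. This is $\Delta_Z$ on functions and one-forms, and $\Delta_Z+2\mathring R_F$ on symmetric two-tensors. Let $T$ range over the tensors
\[
1,\ df,\ df^2,\ \ric_F\quad\text{(Case I)},\qquad
1,\ df,\ \xi,\ df^2,\ df\odot\xi,\ \xi^2\quad\text{(Case II)}.
\]
Put $b_T=\rho^{-1}$ if $T=\ric_F$, and $b_T=1$ otherwise. Then
\begin{equation}\label{LT}
T=O(b_T),\qquad L_FT=O(b_T\rho^{-3/2}).
\end{equation}
Indeed, the soliton identities give $L_Fdf=0$ and $L_F\ric_F=0$, and express $\Rm_F(Z,\cdot,\cdot,\cdot)$ linearly in $\nabla\ric_F$. On the cigar $\nabla T$ decays like $e^{-f}$, so there $L_FT=O(e^{-3f/4})$.

On $\{f\ge a\}$, where $\rho$ and $w$ are comparable, every invariant symmetric two-tensor is uniquely a sum $\sum_T T\odot\zeta_T(\tau)$. Here $\zeta_T$ is a family of tensors on $N$ of rank complementary to that of $T$. The sum is $O(b)$ if and only if each $\zeta_T$ is $O(b/b_T)$.

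\begin{lemma}\label{reduce}
If $\zeta=O(b)$ and $\partial_\tau\zeta=O(b/w)$, then on all of $M$
\[
L(T\odot\zeta)=(L_FT)\odot\zeta+T\odot\square\zeta+O(b\,b_T\,w^{-1}\rho^{-1/2}).
\]
\end{lemma}

\begin{proof}
Replace $G$ by the product in (\ref{frozen}), and $\zeta$ by $\zeta(\tau(p))$. Both changes have relative size $O(\rho^{1/2}w^{-1})$. Hence
\[
\Delta_L(T\odot\zeta)=\Delta_LT\odot\zeta+T\odot\Delta_L\zeta
\]
up to the stated error. Next, $X=\kappa Z+O(w^{-1})$ and $\kappa Z(\tau)=1-R_F$. In Case II the connection changes $\Lie_Z\xi$ by $O(w^{-3/2})$, and on the cigar $(\kappa-1)\Lie_ZT=O(a^{-1}e^{-3f/4})$. So $\Lie_X(T\odot\zeta)=\Lie_ZT\odot\zeta+T\odot\partial_\tau\zeta$ up to the same error.
\end{proof}

We have $\square R_h=-2|\ric_h|^2$. By Lemma \ref{heat} choose $\nu,\eta=O(a^{-1}z^{-1/2})$ with $\square\nu=\frac12|\Omega|^2$ and $\square\eta=-\Xi$. Set
\begin{align*}
u_1&=R_h\,df^2+\nu\,\xi^2+\eta,\\
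q_0&=2(\kappa-1)\ric_F+R_h\,L_F(df^2)+\nu\,L_F(\xi^2).
\end{align*}
Thus $q_0=O(w^{-1}\rho^{-3/2})$ in Case I, and $q_0=O(a^{-1}e^{-3f/4})$ in Case II.

\begin{prop}\label{approx}
For every $m'\geq 1$ there is a tensor $u=O(a^{-1}z^{-1/2})$, equal to $u_1$ on $\{f\le a\}$, such that
\[
\Phi(u)=\begin{cases}q_0+O(a^{-3/2}\rho^{-1})&\text{on }\{f\le a\},\\
O(a^{-3/2}z^{-m'}\rho^{-1})&\text{on }\{f\ge a\}.\end{cases}
\]
It depends continuously on $\lambda$ in $C^\infty_{\rm loc}$.
\end{prop}

\begin{proof}
Lemmas \ref{error} and \ref{reduce}, together with $Q(u_1)=O(a^{-2}z^{-1}\rho^{-1})$, give $\Phi(u_1)=q_0+O(a^{-3/2}z^{-1}\rho^{-1})$. This proves the case $m'=1$.

Suppose that $u$ works for $m'$. Let $\chi$ be a cutoff function of $f/a$, equal to $0$ for $f\le a$ and to $1$ for $f\ge2a$. Write $\chi\Phi(u)=\sum T\odot q_T$. By Lemma \ref{heat} solve $\square\zeta_T=-q_T$, with a loss of $\frac14$ in the exponent of $z$. Then
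\[
v=\chi\sum T\odot\zeta_T=O(a^{-3/2}z^{-m'+1/4}).
\]
On $\{f\ge2a\}$, Lemma \ref{reduce} and (\ref{LT}) give
\[
\Phi(u)+Lv=O(a^{-3/2}z^{-m'+1/4}\rho^{-3/2}).
\]
On $\{a\le f\le2a\}$, where $z$ is bounded, they give $\Phi(u)+Lv=O(a^{-3/2}\rho^{-1})$. As $u$ and $v$ are $O(z^{-1/2})$, we also have $Q(u+v)-Q(u)=O(a^{-3/2}z^{-m'-1/4}\rho^{-1})$. So $u+v$ works for $m'+\frac14$. Continuity follows from Lemma \ref{heat}.
\end{proof}

\section{\bf Barriers}

Fix the H\"older exponent $\alpha=\frac14$. For a weight $b$ let $\|v\|_{j,b}$ be the supremum over $p\in M$ of $b(p)^{-1}$ times the scale-invariant $C^{j,\alpha}$ norm of $\exp_p^*v$ on the ball of radius $c\sqrt{\rho(p)}$. For an exponent $m$ to be chosen, put
\[
\begin{array}{lll}
\psi=\rho^{-5/4}z^{-m},&L_1=L&\text{in Case I},\\
\psi=\rho^{-1/4}z^{-m},&L_1=L-2\mathring R_F&\text{in Case II}.
\end{array}
\]
Let $\cX$ and $\cY$ be the spaces of invariant symmetric two-tensors with norms $\|\cdot\|_{2,\psi}$ and $\|\cdot\|_{0,\psi/\rho}$. The norms for different $\lambda$ are uniformly equivalent, and we use those for $\lambda=0$. If $\|u\|_{2,1}$ and $\|u'\|_{2,1}$ are small, then
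\begin{equation}\label{quad}
\|Q(u)-Q(u')\|_{\cY}\le C\big(\|u\|_{2,1}+\|u'\|_{2,1}\big)\|u-u'\|_{\cX}.
\end{equation}

\begin{lemma}\label{barrier}
Let $U=2|\ric_F|^2/R_F$ in Case I and $U=0$ in Case II. There is a constant $C_0$ such that
\[
\langle L_1v,v\rangle\le\langle\Delta_Xv,v\rangle+\Big(U+\frac{C_0}{a+f}\Big)|v|^2 .
\]
If $m$ is large, and $a$ is large depending on $m$, there is a function $\psi_*$ comparable to $\psi$ with
\[
\Big(\Delta_X+U+\frac{C_0}{a+f}\Big)\psi_*\le-c\,\psi_*/\rho .
\]
\end{lemma}

\begin{proof}
By (\ref{frozen}), $Lv=\Delta_Xv+2\mathring R_Fv+O(w^{-1})*v$. This gives the first claim in Case II.

In Case I let $K_1,K_2>0$ be the radial and tangential sectional curvatures of $F$. The operator $\mathring R_F$ is $-K_1$ on mixed radial-tangential tensors, and $-K_2$ on trace-free tangential ones. On the remaining plane its determinant is $-kK_1^2$. So it has exactly one positive eigenvalue $\mu_+$, and $\mathring R_F(\mathring R_F-\mu_+)\ge0$. Evaluating this quadratic form on $g_F$ gives $\mu_+R_F\le|\ric_F|^2$, as required.

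On functions of $f$, (\ref{ansatz}) gives $\Delta_X=\Delta_F+\kappa Z$. We take $\psi_*=R_F\vartheta(f)$ in Case I and $\psi_*=\vartheta(f)$ in Case II. Since $\Delta_Zf=1$ and $\Delta_ZR_F=-2|\ric_F|^2$ on $F$,
\[
(\Delta_X+U)\psi_*=\psi_*\,(B\vartheta'+|Z|^2\vartheta'')/\vartheta .
\]
Here $B=1-4\,\ric_F(Z,Z)/R_F$ in Case I and $B=1+(\kappa-1)|Z|^2$ in Case II. In both cases $B\ge1-4|Z|^2$. Also $B\ge\frac12$ for $f$ larger than some $f_1$, because $2\,\ric_F(Z)=-\nabla R_F=O(\rho^{-3/2})$.

Choose a positive nondecreasing function $\omega(f)$ with $\omega'=4\omega$ on $[0,f_1]$ and $\omega=1$ on $[f_1+1,\infty)$. Then $\omega B+\omega'|Z|^2\ge2c_0$, where $c_0=\omega(0)/4$. Define $\vartheta$ by
\[
\vartheta(0)=1,\qquad\vartheta'=-\omega\ell\vartheta,\qquad \ell=\frac1{4(f_2+f)}+\frac m{a+f}.
\]
Then $\psi_*$ is comparable to $\psi$, and
\[
(\Delta_X+U)\psi_*\le-\ell\,\psi_*\big(2c_0-\ell-|\ell'|/\ell\big).
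\]
This is at most $-c_0\ell\psi_*$ if the constant $f_2$ is large and $a$ is large. It remains to take $m\ge C_0/c_0$.
\end{proof}

Fix $m\ge2$ so that the lemma holds for both $m$ and $m-1$.

\begin{prop}\label{invert}
For large $a$, the operator $L_1:\cX\to\cY$ is invertible, and its inverse is bounded independently of $a$.
\end{prop}

\begin{proof}
Let $L_1v=q$. At a positive interior maximum of $|v|/\psi_*$, Lemma \ref{barrier} and Kato's inequality give $|v|/\psi_*\le C\rho|q|/\psi_*$. So the Dirichlet problem on $\{f\le j\}$ is uniquely solvable, with $|v|\le C\|q\|_\cY\,\psi$. Letting $j\to\infty$ gives a solution on $M$ with this bound. It is the only solution bounded by a multiple of $\psi$, by the same argument with the barrier for $m-1$.

The drift $X$ is large at the scale $\sqrt\rho$, so we estimate derivatives by a parabolic argument. Let $\Psi_t$ be the flow of $X$. The tensor $\hat v=\Psi_{-t}^*v$ satisfies
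\[
\partial_t\hat v=\Delta_L\hat v-\Psi_{-t}^*q
\]
for the metrics $\Psi_{-t}^*G$, with an extra zeroth-order term of size $O(\rho^{-1})$ in Case II. Work on a ball of radius comparable to $\sqrt{\rho(p)}$ in $T_pM$, for $-\rho(p)\le t\le0$. There the pulled-back weights change by bounded factors. Since $\Lie_XG=O(\rho^{-1})$, parabolic rescaling by $\rho(p)$ gives a uniformly parabolic system with scalar principal part, whose coefficients have bounded derivatives.

The interior Schauder estimate of \cite{Bra}, \cite{Kn} bounds the spatial $C^{2,\alpha}$ norm of a solution by its supremum and the supremum in time of the spatial $C^\alpha$ norm of the source. It needs no H\"older continuity in time. Lower-order terms are absorbed by interpolation. Applying it at $t=0$ gives $\|v\|_\cX\le C\|q\|_\cY$.
\end{proof}

From now on $u$ is the tensor of Proposition \ref{approx} with $m'=m+2$.

\begin{prop}\label{caseI}
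In Case I, for large $a$, there is $v\in\cX$ with $\|v\|_\cX\le Ca^{-1/4}$ and $\Phi(u+v)=0$.
\end{prop}

\begin{proof}
As $\rho\le Caz$, Proposition \ref{approx} gives $\|\Phi(u)\|_\cY\le Ca^{-1/4}$. By (\ref{quad}) and Proposition \ref{invert}, the map
\[
v\mapsto-L^{-1}\big(\Phi(u)+Q(u+v)-Q(u)\big)
\]
is a contraction of a ball of radius $C'a^{-1/4}$ in $\cX$.
\end{proof}

\section{\bf Analysing the cigar tip}

We now consider Case II, where the term $2\mathring R_F$ was left out of $L_1$. It cannot be restored directly, because $L_F$ has the rapidly decaying kernel element $\ric_F$. For a tensor $q$ which decays exponentially in $f$, define a function on $N$ by
\[
\Pi(q)=\frac1{4\pi}\int_F\tr_Fq\;dA .
\]
This depends only on the conformal class of the fibre metric. On invariant functions $dA=4\pi\,df$, so $\Pi(\ric_F)=1$ and $\Pi(R_F\ric_F)=\frac12$.

We first solve a model problem on the Riemannian product $F\times(N,h(0))$. Let $\cZ^j$ be the space of invariant symmetric two-tensors $v$ there for which $e^{f/2}v$ is bounded in $C^{j,\alpha}$ on unit balls. Let $\mathcal P=\Delta_Z+2\mathring R_F$, where $\Delta$ is now the Laplacian of the product.

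\begin{lemma}\label{model}
The operator $\mathcal P:\cZ^2\cap\ker\Pi\to\cZ^0\cap\ker\Pi$ is invertible, and its inverse is bounded independently of $a$.
\end{lemma}

\begin{proof}
The operator preserves the multiples of $g_F$ and their orthogonal complement. On the complement $\mathring R_F\le0$. Since $\Delta_Ze^{-\beta f}\le-\beta(1-\beta)e^{-\beta f}$ for $0<\beta<1$, we can argue there as in Proposition \ref{invert}. We use the barriers with $\beta=\frac12$ and $\beta=\frac14$, and ordinary Schauder estimates.

On tensors $y\,g_F$ the operator acts by
\[
\mathcal Py=\Delta_Zy+R_Fy=\partial_f\big((1-e^{-f})(\partial_fy+y)\big)+\Delta_Ny .
\]
Hence $\Pi\mathcal P=\Delta_N\Pi$. The same barriers show that $\mathcal P-2$ is invertible, and it restricts to an isomorphism between the kernels of $\Pi$. By the continuity method it is enough to prove a uniform estimate for $(\mathcal P-\mu)y=q$, where $0\le\mu\le2$ and $\int_0^\infty y\,df=\int_0^\infty q\,df=0$.

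Put $I=\int_0^fy\,df$. This vanishes at $f=0$ and at infinity, and
\[
(1-e^{-f})(\partial_f^2I+\partial_fI)+\Delta_NI-\mu I=\int_0^fq\,df .
\]
The right side is bounded by $C\|q\|_{\cZ^0}\,b$, where $b=e^{-f/2}-e^{-3f/2}$. As $(1-e^{-f})(b''+b')\le-\frac14b$, the maximum principle gives $|I|\le C\|q\|_{\cZ^0}\,b$. Averaging $y=\partial_fI$ over $[f,f+\epsilon]$, we find for $0<\epsilon\le1$ that
\[
e^{f/2}|y|\le C\epsilon^{-1}\|q\|_{\cZ^0}+C\epsilon^{1/2}\|y\|_{\cZ^2}.
\]
For small $\epsilon$, this and the Schauder estimate give $\|y\|_{\cZ^2}\le C\|q\|_{\cZ^0}$.
\end{proof}

To remove the obstruction $\Pi$ we let the position of the tip vary over $N$. For $s\in\R$ put
\[
g_s=\frac{4|dx|^2}{e^s+|x|^2},\qquad f_s=\log(e^s+|x|^2),\qquad R_s=\frac{e^s}{e^s+|x|^2}.
\]
This is the cigar pulled back by $x\mapsto e^{-s/2}x$. It has potential $f_s$, scalar curvature $R_s$, and the same soliton field $Z$. Write $\ric_s$ and $L_{F,s}$ for its Ricci tensor and its operator $L_F$. We have $\partial_sg_s=-2\,\ric_s$ and $\partial_sR_s=R_s-R_s^2$.

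Now let $s\ge0$ be a function in a bounded subset of $C^{2,\alpha}(N,\bar h(0))$. Keeping the same horizontal spaces, define
\[
G_s=g_s+h(f_s/\kappa),\qquad X_s=X+R_s\nabla s .
\]
Derivatives of $s$ are taken with respect to $h(0)$, so $|\nabla s|\le Ca^{-1/2}$ and $|\nabla^2s|\le Ca^{-1}$. Define $\Phi_s$, $L_s$, $Q_s$ as in (\ref{Phi}), using $(G_s,X_s)$ in place of $(G,X)$. The differences $G_s-G$ and $X_s-X$ are bounded by $C\rho^Ce^{-f}$, in $C^{2,\alpha}$ and $C^{1,\alpha}$ respectively. In particular (\ref{quad}) holds for $Q_s$.

\begin{lemma}\label{tip}
We have $\|\Phi_s(u)-q_s\|_\cY\le Ca^{-5/4}$, where
\[
q_s=2\big(\kappa-1-\Delta s-(1-R_s)|\nabla s|^2\big)\ric_s+R_s^2\,ds^2+L_{F,s}(R_h\,df^2+\nu\,\xi^2)
\]
and $R_h$, $\nu$ are evaluated at $\tau=0$. Moreover
\begin{equation}\label{proj}
a\,\Pi(q_s)=V+2\lambda-2\bar\Delta s-|\bar\nabla s|^2,
\end{equation}
where bars refer to $\bar h(0)$, and $V=a(R_h+\nu)|_{\tau=0}$ is a smooth function independent of $a$ and $\lambda$.
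\end{lemma}

\begin{proof}
On $\{f\ge(\log a)^2\}$ the tensors $\Phi_s(u)-\Phi(u)$, $q_s$ and $q_0$ are bounded by $C\rho^Ce^{-f}$ in $C^\alpha$. There the estimate follows from Proposition \ref{approx}.

On $\{f\le(\log a)^2\}$ we work on unit balls and suppress powers of $\log a$. Use normal coordinates for $h(0)$ at a point $y_0\in N$, and the radial gauge for $\theta(0)$. The pair $(G_s,X_s)$ is then a perturbation of the product of the cigar $g_{s(y_0)}$ with flat $\R^n$, which is an exact soliton. The perturbation has two parts. The first, of size $a^{-1/2}$, comes from the variation of $s$ and the term $R_s\nabla s$. The second, of size $a^{-1}$, comes from $h$, $\theta$ and $\kappa$. Cross terms are bounded by $Ca^{-3/2}$, so to this accuracy we may compute their contributions to $\Phi_s(0)$ separately.

For the first, apply (\ref{general}) with $B=\R^n$, $\sigma=s$, ${\sf h}=g_s$ and $c=0$, and add $\Lie_Zg_s=2\,\ric_s$. Here $P=-\ric_s$ and $P'-2P^2=-(1-R_s)\ric_s$. The result is
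\[
R_s^2\,ds^2-2\big(\Delta s+(1-R_s)|\nabla s|^2\big)\ric_s .
\]
For the second, $s$ is constant, and Lemma \ref{error} gives $2(\kappa-1)\ric_s$.

In this region $u=u_1=O(a^{-1})$. To the same accuracy we may drop $Q_s(u)$, replace $L_s$ by the operator of the product, and freeze $R_h$, $\nu$ and $\eta$. This gives the last term of $q_s$. So $\Phi_s(u)-q_s$ is bounded in $C^\alpha$ by $Ca^{-3/2}(\log a)^C$, which proves the estimate.

On any cigar, $\tr L_Fv=\dv(\nabla\tr v+(\tr v)Z)$. By the divergence theorem the last term of $q_s$ contributes $R_h+\nu$ to $\Pi(q_s)$. The other terms contribute $2(\kappa-1)-2\Delta s-|\nabla s|^2$. Finally, $V$ is independent of $a$ because Lemma \ref{heat} commutes with rescaling.
\end{proof}

Identify invariant tensors on $M$ with those on $F\times N$, using horizontal lifts and the fibrewise isometries $x\mapsto e^{-s/2}x$. This preserves $\Pi$, takes $\ric_s$ to $\ric_F$, and distorts local H\"older norms by at most a power of $\rho$. For $\hat q\in\cZ^0$ put $I_s\hat q=\mathcal P^{-1}(\hat q-\Pi(\hat q)\ric_s)$. Then
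\begin{equation}\label{param}
\begin{split}
\|I_s\hat q\|_\cX&\le C\|\hat q\|_{\cZ^0},\\
\|L_sI_s\hat q-\hat q+\Pi(\hat q)\ric_s\|_\cY&\le Ca^{-1/3}\|\hat q\|_{\cZ^0}.
\end{split}
\end{equation}
Indeed, on $\{f\le(\log a)^2\}$ the chain rule shows that the coefficients of $L_s-\mathcal P$ are bounded in $C^\alpha$ by $Ca^{-1/2}(\log a)^C$. On the rest of $M$ each term is bounded by $C\rho^Ce^{-f/2}\|\hat q\|_{\cZ^0}$.

\begin{prop}\label{caseII}
In Case II, for large $a$, there are $s$ and $\lambda$, bounded independently of $a$, and $v\in\cX$ with $\|v\|_\cX\le Ca^{-1}$, such that $\Phi_s(u+v)=0$.
\end{prop}

\begin{proof}
Let $\varepsilon$ be a function in the unit ball of $C^\alpha(N,\bar h(0))$. Let $-2\lambda'$ be the first eigenvalue of $-4\bar\Delta+V+\varepsilon$, and let $e^{s'/2}$ be the positive eigenfunction with $\min s'=0$. Thus
\begin{equation}\label{ground}
2\bar\Delta s'+|\bar\nabla s'|^2=V+\varepsilon+2\lambda' .
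\end{equation}
By the Harnack and Schauder estimates, $|\lambda'|$ and $\|s'\|_{C^{2,\alpha}}$ are bounded by a constant $\Lambda$ depending only on $V$ and $\bar h(0)$. Let $\mathcal K$ be the set of triples $(q,s,\lambda)$ with
\[
\|q\|_\cY\le a^{-6/5},\qquad s\ge0,\qquad\|s\|_{C^{2,\alpha}(N,\bar h(0))}\le\Lambda,\qquad|\lambda|\le\Lambda .
\]
It is convex, and compact for locally uniform convergence.

Given such a triple, set
\[
v_1=L_1^{-1}q,\qquad\hat q=q_s+(L_s-L_1)v_1,\qquad v=v_1-I_s\hat q .
\]
The coefficients of $L_s-L_1$ are bounded in $C^\alpha$ by $C\rho^Ce^{-f}$. Hence
\[
\|\hat q-q_s\|_{\cZ^0}\le Ca^{-6/5},\qquad\|\hat q\|_{\cZ^0}+\|v\|_\cX\le Ca^{-1}.
\]
By Lemma \ref{tip}, (\ref{param}) and (\ref{quad}),
\begin{equation}\label{resid}
\Phi_s(u+v)=q+\Pi(\hat q)\,\ric_s-q',\qquad\|q'\|_\cY\le Ca^{-5/4}.
\end{equation}
Put $\varepsilon=a\,\Pi(\hat q-q_s)$. Passing from $h(0)$ to $\bar h(0)$ multiplies $C^\alpha$ norms by at most $Ca^{\alpha/2}$, so
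\[
\|\varepsilon\|_{C^\alpha(N,\bar h(0))}\le Ca^{1+1/8-6/5}=Ca^{-3/40}.
\]
For large $a$ we may therefore define $(s',\lambda')$ by (\ref{ground}), and $(q,s,\lambda)\mapsto(q',s',\lambda')$ maps $\mathcal K$ to itself.

This map is continuous. The tensor $u$ depends continuously on $\lambda$. Each of $v_1$, $I_s\hat q$ and $(s',\lambda')$ is the unique solution of its equation and obeys uniform $C^{2,\alpha}$ bounds. By Arzel\`a--Ascoli they converge in $C^2_{\rm loc}$ when the data converge, and exponential decay lets us pass to the limit in $\Pi$.

The Schauder--Tychonoff theorem now gives a fixed point. There $\Pi(\hat q)=0$ by (\ref{proj}) and (\ref{ground}), so $\Phi_s(u+v)=0$ by (\ref{resid}).
\end{proof}

\section{\bf The solitons}

In Case I put $s=0$, $G_s=G$, $X_s=X$ and $f_s=f$. In both cases we have found a solution $g=G_s+u+v$, $Y=X_s+W$ of (\ref{RS}), with
\begin{equation}\label{close}
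\|g-G_s\|_{2,\rho^{-1/2}}\le Ca^{-1/4}.
\end{equation}
The metric $g$ is complete, and $Y$ is bounded and hence complete.

So far $g$ is $C^{2,\alpha}$ and $Y$ is $C^{1,\alpha}$. The contracted Bianchi identity shows that
\begin{equation}\label{Bianchi}
\Delta Y+\ric(Y)=0
\end{equation}
holds weakly. In harmonic coordinates (\ref{RS}) and (\ref{Bianchi}) are elliptic for $g$ and $Y$ respectively, so both are smooth (cf.\ \cite{DK} and \cite[\S3]{DW}). The harmonic atlas is $C^3$-compatible with the original one, so it defines the same smooth manifold up to diffeomorphism.

\begin{lemma}\label{gradient}
For large $a$ the vector field $Y$ is a gradient.
\end{lemma}

\begin{proof}
We work with the metric $g$ and identify $Y$ with a one-form. The form $\beta_0=Y-\kappa\,df_s$ tends to zero at infinity. As $a\to\infty$ we have $\Delta_Yf_s=1+o(1)$ and $|\nabla f_s|^2\le1+o(1)$, uniformly on $M$. So $b=e^{-f_s/2}$ satisfies $\Delta_Yb<0$ everywhere. Also $f_s$ is proper and $\Delta_Yf_s$ is bounded, so for $\mu>0$ the maximum principle for $\Delta_Y-\mu$ applies to bounded functions.

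On one-forms let $\mathcal D=\Delta_L+\Lie_Y$. Then $\mathcal D\,d=d\,\Delta_Y$. By (\ref{RS}) and (\ref{Bianchi}),
\[
\mathcal DY=0,\qquad\langle\mathcal D\beta,\beta\rangle=\langle\Delta_Y\beta,\beta\rangle\quad\text{for every }\beta .
\]
For $\mu>0$ let $\phi_\mu$ be the bounded solution of $(\Delta_Y-\mu)\phi_\mu=-\kappa\Delta_Yf_s$. Put $\beta_\mu=\beta_0-d\phi_\mu$, which is bounded by elliptic estimates. Then $\mathcal D\beta_\mu=-\mu\,d\phi_\mu=\mu(\beta_\mu-\beta_0)$, and therefore
\[
(\Delta_Y-\mu)|\beta_\mu|^2\ge-\mu|\beta_0|^2 .
\]
Given $\epsilon>0$, choose $C_\epsilon$ with $|\beta_0|^2\le\epsilon-C_\epsilon\Delta_Yb$ on $M$. The maximum principle gives $|\beta_\mu|^2\le\epsilon+\mu C_\epsilon b$. So $\beta_\mu\to0$ uniformly as $\mu\to0$. Thus $Y$ is a uniform limit of exact forms. Its integral around every loop vanishes, and it is exact.
\end{proof}

Since $\beta_0\to0$ at infinity, the potential of $Y$ is asymptotic to $\kappa f$. We can now state the main result.

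\begin{thm}\label{main}
Let $\bar h(\tau)$ be an ancient Ricci flow on a closed connected manifold $N$ which emerges from a shrinker $h_\infty$. This includes the flow of any compact shrinker and any noncollapsed Type I ancient flow. Let $M$ be either
\begin{enumerate}
\item[(I)] $\R^{k+1}\times N$ with $k\ge2$, or
\item[(II)] the total space of any complex line bundle over $N$, including $\R^2\times N$.
\end{enumerate}
For every sufficiently large $a$, $M$ carries a complete steady gradient Ricci soliton $g$, invariant under $O(k+1)$ or $U(1)$ respectively, with the following properties.
\begin{enumerate}
\item[(a)] It is not Ricci-flat, and $|\Rm|\le C/(1+f)$. Infinitely many of these solitons are pairwise non-homothetic.
\item[(b)] For each $\tau\ge0$, the quotient metric induced on $N$ by $a^{-1}g$ on $\{f=a\tau\}$ converges uniformly to $\bar h(\tau)$ as $a\to\infty$.
\item[(c)] In case {\rm(I)} the soliton is noncollapsed on all scales, and its scalar curvature is comparable to $(1+f)^{-1}$. As $p\to\infty$, the pointed manifolds $(M,f(p)^{-1}g,p)$ subconverge, along every sequence, to $\R\times S^k\times(N,h_\infty)$, the sphere having radius $\sqrt{2(k-1)}$.
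\item[(d)] In case {\rm(II)}, as $f\to\infty$, the circle orbits have length tending to $4\pi$. The quotient metrics on the level sets, divided by $f/\kappa$, converge to $h_\infty$ modulo diffeomorphisms.
\end{enumerate}
\end{thm}

\begin{proof}
Existence follows from Propositions \ref{caseI} and \ref{caseII} and Lemma \ref{gradient}. The curvature bound, (b), (d) and the limit in (c) follow from (\ref{close}), (\ref{frozen}) and (\ref{emerge}). The convergence in (c) is smooth by Shi's derivative estimates \cite{Sh}.

As $a\to\infty$, the scalar curvature $R$ of $g$ differs uniformly by $o(1)$ from that of the model fibre. So $\sup R\to1$, and the homothety invariant
\[
(\sup R)^{\dim M/2}\;{\rm vol}\{R\ge\tfrac12\sup R\}
\]
is comparable to $a^{n/2}$. This proves (a).

In case (I), (\ref{frozen}) and (\ref{close}) give $|R-R_F-R_h|\le Ca^{-1/4}\rho^{-1}$. Compact ancient flows have $R_h\ge0$, so $R$ is comparable to $\rho^{-1}$. A ball $B(p,r)$ on which $|\Rm|\le r^{-2}$ therefore has $r\le C\sqrt{\rho(p)}$. By (\ref{frozen}) and (\ref{close}) such a ball has volume at least $c\,r^{\dim M}$.
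\end{proof}

A standard argument shows that only shrinkers can appear in (c). So the theorem determines exactly which metrics on $N$ occur there.

\begin{prop}\label{converse}
Let $(M,g,f)$ be a complete steady gradient soliton with $R+|\nabla f|^2=1$, such that $f\to\infty$ and $f|\Rm|$ stays bounded at infinity. Suppose that, along every sequence $p\to\infty$, $(M,f(p)^{-1}g,p)$ subconverges smoothly to $\R\times\Sigma$, where $\Sigma=S^k\times(N,h_\infty)$ is a fixed compact Riemannian product. Then $h_\infty$ is a gradient shrinker.
\end{prop}

\begin{proof}
Let $g(t)$ be the Ricci flow of the soliton. The flows $f(p)^{-1}g(f(p)t)$, $-1\le t\le0$, subconverge to a complete flow of bounded curvature. Since $|\nabla f|\to1$ at infinity, its slice at $t=-1$ is $\R\times\Sigma$ with the metric doubled, and its slice at $t=0$ is $\R\times\Sigma$.

By uniqueness of complete flows of bounded curvature \cite{CZ}, the limit is the product of $\R$ with a flow on $\Sigma$. Isometries between the product slices preserve the $\R$ direction, since it is the direction of the only lines. So the flow on $\Sigma$ is a shrinking breather, and hence a gradient shrinker \cite[\S3]{Pe}. Now restrict the shrinker equation to the totally geodesic factor $N$.
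\end{proof}

\begin{rmk}
The solitons of \cite{DW} correspond to the flows $\sum_{i=2}^r(c_i+2\lambda_i\tau)h_i$ on a product of Einstein manifolds with $\ric(h_i)=\lambda_ih_i$. The constants $c_i$ account for their $r-1$ parameters. For these flows the ordinary differential equations also give solitons for which $a$ is not large, and show that the Ricci curvature is nonnegative. We claim neither statement for general flows.

Our method does not decide whether collapsed or Type II compact ancient flows are limits of steady solitons, because the proof of Lemma \ref{heat} uses the discrete spectrum of a compact limiting shrinker. It also leaves open the case of general vector bundles of rank greater than two.
\end{rmk}

\end{document}
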